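\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\eb{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}

\title[Uniform bounds for the Kuramoto--Sivashinsky equation]{Uniform bounds for infinite-energy solutions of the convective Cahn--Hilliard and Kuramoto--Sivashinsky equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Cahn--Hilliard equation on the line with a Burgers drift and a globally Lipschitz nonlinearity. The main example is the Kuramoto--Sivashinsky equation. For arbitrary bounded data, we prove that the time averages of the local energy are bounded uniformly in space and time, and that the maximum norm grows at most logarithmically. For $L$-periodic solutions of zero mean, the mean energy is bounded by an absolute constant, there is an absorbing ball of radius $C\log L$ in $L^\infty$, and the attractor has dimension at most $CL$. For the Kuramoto--Sivashinsky equation, this proves the conjectured extensivity of the mean energy and of the dimension. The proof rests on an energy estimate whose weight depends on the primitive of the solution.
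\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with the convective Cahn--Hilliard equation
\begin{equation}\label{CH}
u_t+uu_x=(-u_{xx}+f(u))_{xx},\qquad x\in\R,
\end{equation}
with bounded initial data which need not decay at infinity. We assume that
\begin{equation}\label{f}
f\in C^\infty(\R),\qquad |f'|\le1 .
\end{equation}
Any other Lipschitz constant is reduced to $1$ by scaling, so double-well potentials which are quadratic at infinity are included. The most important case is $f(u)=-u$, which gives the Kuramoto--Sivashinsky (KS) equation
\begin{equation}\label{KS}
u_t+uu_x+u_{xx}+u_{xxxx}=0 .
\end{equation}
It is the limit of the cubic convective Cahn--Hilliard equation under strong driving, see \cite{GNDZ}.

Our starting point is the work of Pennant and Zelik \cite{PZ} on infinite-energy solutions of the Cahn--Hilliard equation in $\R^3$. They use a weighted energy estimate in which the width of the weight is adjusted to the length of the time interval. This gives bounds that grow polynomially in time, and they obtain dissipativity only after adding a linear damping term. Behind this lies a general question: can a fourth order conservation law with negative diffusion, and without a maximum principle, accumulate more and more energy when the domain is large? The question is sharpest for \eqref{KS}. There is no free energy as in \cite{PZ}. Moreover, all constant states are equally unstable, whereas the bound of Caffarelli and Muler \cite{CM} for the Cahn--Hilliard equation concerns nonlinearities for which large constants are stable.

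For \eqref{KS}, the question is traditionally posed for $L$-periodic solutions with zero mean. Computations indicate that the time average of $L^{-1}\|u\|^2_{L^2(0,L)}$ is bounded independently of $L$ and that the dimension of the attractor is proportional to $L$, see \cite{Man,GF}. Proving this \emph{extensivity} is a long-standing problem. Nicolaenko, Scheurer and Temam \cite{NST} found an absorbing ball of radius $O(L^{5/2})$ in $L^2(0,L)$ for odd solutions. The symmetry was removed in \cite{Il,Go,CEES}, and the radius was reduced to $O(L^{8/5})$ in \cite{CEES}, to $O(L^{3/2})$ by Bronski and Gambill \cite{BG}, and to $o(L^{3/2})$ by Giacomelli and Otto \cite{GO}. Otto \cite{Ot} bounded the space-time averages of the derivatives of order $\alpha\in(1/3,2]$ by a power of $\log L$, and this power was lowered in \cite{GJO}. For $u$ itself, these results bound the mean energy by $O(L^{2/3+})$. To the best of our knowledge, no better estimate is available, and on the whole line we know of no bound that is better than polynomial in time.

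We prove the conjectured bounds for the mean energy and the dimension, for the whole class \eqref{f}. With an absolute constant $C$, every solution on the line satisfies
\begin{gather*}
\sup_{x_0\in\R}\frac1T\int_0^T\!\!\int_{x_0-1}^{x_0+1}u^2\,dx\,dt\le C(1+\|u_0\|_{L^\infty}^2),\qquad T\ge1,\\
\|u(t)\|_{L^\infty}\le C\big(\|u_0\|_{L^\infty}+\log(2+t)\big),
\end{gather*}
see Theorem \ref{Th.line}. Every $L$-periodic solution with zero mean, $L\ge2$, satisfies
\begin{equation}\label{main}
\limsup_{T\to\infty}\frac1{TL}\int_0^T\!\!\int_0^Lu^2\,dx\,dt\le C,\qquad
\limsup_{t\to\infty}\|u(t)\|_{L^\infty}\le C\log L,
\end{equation}
and the attractor has dimension at most $CL$, see Theorem \ref{Th.per} and Corollary \ref{Cor.dim}. We do not know whether the logarithms can be removed from the estimates that are pointwise in time.

The idea is as follows. The primitive $h$ of $u$ solves a perturbed Hamilton--Jacobi equation, and the mean energy is twice the mean rate at which $h$ decreases. It is therefore enough to control how fast the \emph{minimum} of $h$ can fall. For smooth solutions of $h_t+\frac12h_x^2=0$ and any function $\varphi$, one has
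$$
\frac d{dt}\int\varphi(h)\frac{u^2}2\,dx=\frac1{12}\int\varphi'(h)u^4\,dx .
$$
For decreasing $\varphi$, this is a superlinear damping: the drift carries energy away from the places where $h$ is low. We show that the effect survives the fourth order term and beats the linear instability. As a result, $u$ is bounded near the minimum of $h$, however large it may be elsewhere, and the minimum falls at a bounded rate.

Quartic terms of this kind are a known div--curl effect for the Burgers equation. They are used in \cite{DOW,GO}, and the comparison of KS with the inviscid equation at large scales is also taken from \cite{GO}. The new ingredients are the localization to the sublevel sets of $h$ and the approximate comparison principle that follows from it. The passage from that principle to a logarithmic gradient bound is in the spirit of the work \cite{KKS} on velocities of Lagrangian minimizers.

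The paper has the following structure.

Section \ref{s2} collects the symmetries of the equation and three elementary lemmas.

The weighted estimate and the comparison principle are proved in Section \ref{s3}, and the bounds on the whole line are deduced from them in Section \ref{s4}.

Section \ref{s5} treats periodic solutions and their attractor.

Finally, in Section \ref{s6} we apply the results to the strongly driven Cahn--Hilliard equation with the cubic nonlinearity.

\section{Preliminaries: symmetries and the Hopf--Lax operator}\label{s2}

Throughout, $C$ and $c$ denote positive absolute constants. In particular, they do not depend on the function $f$ satisfying \eqref{f}.

Problem \eqref{CH} is locally well posed in $L^\infty(\R)$. Indeed, $\partial_x^je^{-t\partial_x^4}$ has norm $C_jt^{-j/4}$ in this space, so the Duhamel formula gives a unique bounded solution with
\begin{equation}\label{local}
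\|u(t)\|_{L^\infty}\le C(1+\|u_0\|_{L^\infty})\quad\text{for}\quad 0\le t\le c(1+\|u_0\|_{L^\infty})^{-4/3}.
\end{equation}
For $t>0$ this solution is smooth with bounded derivatives, and it can be continued as long as it stays bounded. We write $u=h_x$, where
\begin{equation}\label{h}
h_t+\tfrac12h_x^2+h_{xxxx}=f(h_x)_x .
\end{equation}

The class of equations \eqref{h}, \eqref{f} is invariant under translations and under the transformations
\begin{align}
h(x,t)&\mapsto h(x+pt,t)-px-\tfrac12p^2t,& f&\mapsto f(p+\cdot),&& p\in\R,\label{gal}\\
h(x,t)&\mapsto r^2h(rx,r^4t),& f&\mapsto r^5f(r^{-3}\,\cdot),&& 0<r\le1.\label{scal}
\end{align}
The second one multiplies $u$ by $r^3$.

For a Lipschitz function $g$ and $\tau>0$, set
$$
Q_\tau g(x)=\min_{y\in\R}\Big\{g(y)+\frac{(x-y)^2}{2\tau}\Big\}.
$$
These operators are monotone, commute with the addition of constants, and satisfy $Q_\tau Q_\sigma=Q_{\tau+\sigma}$. Furthermore,
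\begin{equation}\label{Q}
g-\tfrac\tau2(\Lip g)^2\le Q_\tau g\le g,\qquad \Lip Q_\tau g\le\Lip g .
\end{equation}
If $Q_\tau g$ is differentiable at $x$, its derivative is $(x-y)/\tau$, where $y$ is a minimizer. In particular, $\Lip Q_\tau g\le L/(2\tau)$ when $g$ is $L$-periodic.

\begin{lemma}\label{L.lip}
If $\|Q_\tau g-g_1\|_{L^\infty}\le e$ with $e>0$, then $\Lip Q_\tau g\le\Lip g_1+2\sqrt{e/\tau}$.
\end{lemma}
\begin{proof}
Let $G=Q_\tau g$ and $p=G'(x)$. Using the minimizer for $x$ as a competitor for $x+z$, we get $G(x+z)\le G(x)+pz+z^2/(2\tau)$. If $pz\le0$, this gives
$$
|p||z|\le|z|\Lip g_1+2e+z^2/(2\tau).
$$
Take $|z|=2\sqrt{e\tau}$.
\end{proof}

We fix a smooth function $k\ge0$ supported in $(-1,1)$ with $\int k=1$, and put $k_r=r^{-1}k(\cdot/r)$.

\begin{lemma}\label{L.upper}
Let $h$ solve \eqref{h} and let $|u|\le U$ on $\R\times[s,s+\tau]$, where $U\ge1$. Then
\begin{equation}\label{upper}
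h(\cdot,s+\tau)\le Q_\tau h(\cdot,s)+CU(\tau^{1/4}+\tau^{1/2}),
\end{equation}
and
\begin{equation}\label{short}
|h(x,s+\tau)-h(x,s)|\le CU^{2/3}\quad\text{if}\quad\tau\le U^{-4/3}.
\end{equation}
\end{lemma}
\begin{proof}
The function $\bar h=k_r*h$ satisfies $|\bar h-h|\le Ur$ and
$$
|\bar h_t+\tfrac12k_r*u^2|\le CU(r^{-3}+r^{-1}).
$$
The choice $r=U^{-1/3}$ gives \eqref{short}. By Jensen's inequality, $k_r*u^2\ge\bar h_x^2$. Hence the derivative of $\bar h$ along a straight line with velocity $p$ is at most $\frac12p^2+CU(r^{-3}+r^{-1})$. Integrating along such lines and taking $r=\tau^{1/4}+\tau^{1/2}$, we obtain \eqref{upper}.
\end{proof}

\begin{lemma}\label{L.holder}
Let $V$ be a smooth solution of $V_s+V_{\xi\xi\xi\xi}=\partial_\xi B_1+\partial_\xi^2B_2$ in $(-1,1)\times(-1,0]$, with $|V|,|B_1|,|B_2|\le2$. If $|V(0,0)|\ge\delta>0$, then
$$
\int_{-1}^1V(\xi,0)^2\,d\xi\ge c(\delta)>0 .
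$$
\end{lemma}
\begin{proof}
Multiply $V$ by a cut-off function. The product solves the same equation on the line, with zero initial data and with a right-hand side $\sum_{j\le3}\partial_\xi^j\tilde B_j$, where $|\tilde B_j|\le C$. The norm of $\partial_\xi^je^{-s\partial_\xi^4}$ from $L^\infty$ to $C^{1/2}$ is at most $Cs^{-j/4-1/8}$ for $s\le1$, which is integrable. So $V(\cdot,0)$ is bounded in $C^{1/2}[-\frac12,\frac12]$ by an absolute constant, and the assertion follows.
\end{proof}

\section{The key estimate and the comparison principle}\label{s3}

In this section, $h$ is a solution of \eqref{h} on $\R\times[0,T]$ with $|u|\le U$, where $U\ge1$. We compare it from below with the parabola
\begin{equation}\label{psi}
\psi(x,t)=\psi_*-\frac{(x-x_*)^2}{2(T_1-t)},\qquad T_1\ge T+1,
\end{equation}
which solves $\psi_t+\frac12\psi_x^2=0$. The essential point of the following theorem is that the coefficient of $t$ in \eqref{lower} does not depend on $U$.

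\begin{theorem}\label{Th.key}
Let $h\ge\psi$ at $t=0$. Then
\begin{equation}\label{lower}
h(x,t)\ge\psi(x,t)-C(t+U^{2/3}),\qquad x\in\R,\ \ t\in[0,T].
\end{equation}
If, in addition, $T=1$, then
\begin{equation}\label{locen}
\int_{x_*-1}^{x_*+1}u(x,1)^2\,dx\le C\big(U+(h-\psi)_+(x_*,1)\big)^{3/2}.
\end{equation}
\end{theorem}

Let $m(t)$ be a nondecreasing $C^1$ function, and put
$$
W=h-\psi+m,\qquad a=\psi_x,\qquad v=W_x=u-a .
$$
The function $a$ is linear in $x$ and $|a_x|\le1$. By \eqref{h},
\begin{equation}\label{W}
W_t=m'-av-\tfrac12v^2-v_{xxx}+g,\qquad g=f(u)_x,\quad|g|\le|v_x|+1 .
\end{equation}
As $|x|\to\infty$, the function $W$ grows quadratically and $v$ grows at most linearly, uniformly in $t\in[0,T]$.

Given a point $(x_0,t_*)$, we may translate $x_0$ to the origin and apply \eqref{gal}, with $p=a(x_0,t_*)$, to both $h$ and $\psi$. This changes $W$ and $v$ only by the corresponding change of variables, and afterwards
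\begin{equation}\label{frame}
x_0=0,\qquad a(x,t)=-\frac x{T_1-t},\qquad |a|\le|x| .
\end{equation}
The bound $|u|\le U$ will not be used in this frame.

\begin{lemma}\label{L.energy}
There is an absolute constant $\eb_0>0$ with the following property. Let $0<\theta\le\min\{1,t_*\}$, $t_*\le T$, and suppose that
\begin{equation}\label{small}
W>0,\qquad v^2\le\eb_0W^3\qquad\text{on}\quad\R\times(t_*-\theta,t_*].
\end{equation}
Then, for every $x_0\in\R$ and every $H\ge\theta^{-1/2}$,
\begin{equation}\label{energy}
\int_{|x-x_0|\le\sqrt{\theta H}}\frac{v(x,t_*)^2}{(H+W(x,t_*))^4}\,dx\le C\theta^{-1/2}H^{-5/2}.
\end{equation}
\end{lemma}

\begin{proof}
We work in the frame \eqref{frame} and set
$$
\ell=\sqrt{\theta H},\qquad\chi=\frac1{1+x^2/\ell^2},\qquad Z=H+W,\qquad\omega=\chi Z^{-4},\qquad y=\int\omega v^2 .
$$
All integrals are over $\R$. Since $\omega=O(|x|^{-10})$, the integrations by parts below are justified. We have $|\chi^{(j)}|\le C\ell^{-j}\chi$ for $j=1,2$, and $|a\chi'|\le2\chi$. Since $Z_x=v$,
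$$
\omega_x=\chi'Z^{-4}-\frac{4\omega v}Z,\qquad|\omega_x|\le C\zeta\omega,\qquad\text{where}\quad\zeta=1+\frac1\ell+\frac{|v|}Z .
$$
Differentiating $y$ and using $v_t=W_{tx}$, we find
$$
\tfrac12y'=-\int W_tM,\qquad M=\frac{2\omega v^2}Z+(\omega v)_x=\omega v_x-\frac{2\omega v^2}Z+\chi'Z^{-4}v .
$$

We insert \eqref{W} and treat its terms in turn. The first one has the right sign:
$$
-m'\int M=-2m'\int\frac{\omega v^2}Z\le0 .
$$
In the transport term, the cubic expressions cancel:
$$
\int avM=\frac12\int\big(a\chi'Z^{-4}-a_x\omega\big)v^2\le C\int\omega v^2 .
$$
The Burgers term provides the damping:
$$
\frac12\int v^2M=\int\frac{\omega v^4}Z+\frac13\int\omega_xv^3=-\frac13\int\frac{\omega v^4}Z+\frac13\int\chi'Z^{-4}v^3 .
$$
For the last two terms, we write $\int v_{xxx}M=-\int v_{xx}M_x$ and use the bounds
$$
|M|\le C\omega(|v_x|+\zeta|v|),\qquad|M_x-\omega v_{xx}|\le C\omega(\zeta|v_x|+\zeta^2|v|).
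$$
Together with Young's inequality, this gives
\begin{equation}\label{e1}
\frac12y'+\frac13\int\frac{\omega v^4}Z+\frac12\int\omega v_{xx}^2\le C\int\omega\Big(\zeta^2v_x^2+\zeta^4v^2+\frac{|v|^3}\ell+1\Big).
\end{equation}

To remove $v_x$ from the right-hand side, note that $\zeta^2\le3(1+\ell^{-2}+v^2Z^{-2})$ and
$$
\int\omega v_x^2=-\int v(\omega v_x)_x,\qquad\int\frac{\omega v^2v_x^2}{Z^2}=-\frac13\int v^3\Big(\frac{\omega v_x}{Z^2}\Big)_x .
$$
Therefore
$$
\int\omega\zeta^2v_x^2\le C\int\omega\big(\zeta^2|v||v_{xx}|+\zeta^3|v||v_x|\big).
$$
Consequently, for every $\delta>0$,
$$
\int\omega\zeta^2v_x^2\le\delta\int\omega v_{xx}^2+C_\delta\int\omega\zeta^4v^2 .
$$
Thus \eqref{e1} implies
\begin{equation}\label{e2}
\frac12y'+\frac13\int\frac{\omega v^4}Z\le C\int\omega\Big(\frac{v^6}{Z^4}+v^2+\frac{v^2}{\ell^4}+\frac{|v|^3}\ell+1\Big).
\end{equation}

By \eqref{small}, $v^6Z^{-4}\le\eb_0v^4/Z$, so the first term on the right is absorbed if $\eb_0$ is small. This is the only place where the bound $v^2\le\eb_0W^3$ is needed. Since $\ell^2Z\ge\theta H^2\ge1$ and $Z\ge1$, Young's inequality bounds the remaining terms in the bracket by $\delta v^4/Z+C_\delta(Z+Z^3\ell^{-4})$. Finally, $Z\ge H$ and $\int\chi=\pi\ell$, whence
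$$
\int\omega\Big(Z+\frac{Z^3}{\ell^4}\Big)\le\frac{2\pi\ell}{\theta^2H^3},\qquad
y^2\le\int\omega Z\int\frac{\omega v^4}Z\le\frac{\pi\ell}{H^3}\int\frac{\omega v^4}Z .
$$
So $Y=\theta H^3y/\ell$ satisfies
$$
\theta Y'+cY^2\le C\qquad\text{on}\quad(t_*-\theta,t_*].
$$
This Riccati inequality gives $Y(t_*)\le C$, whatever the earlier values of $Y$ are. Hence $y(t_*)\le C\theta^{-1/2}H^{-5/2}$, and \eqref{energy} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th.key}]
We choose absolute constants $\eb\le\eb_0$ (small), $K$ (large) and $\Lambda$ (large), in this order. Set
$$
t_0=U^{-4/3},\qquad\kappa(t)=K\big(1+(t+t_0)^{-1/2}\big),\qquad m(t)=\Lambda U^{2/3}+2\int_0^t\kappa(s)^3\,ds .
$$
Then $m(t)\le C(t+U^{2/3})$. We claim that
\begin{equation}\label{boot}
W>\kappa(t),\qquad v^2<\eb W^3\qquad\text{on}\quad\R\times(0,T].
\end{equation}

\emph{Step 1: the initial layer.} Let $t\le t_0$. Since $\psi$ is nonincreasing in $t$, estimate \eqref{short} gives
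$$
W\ge(\Lambda-C)U^{2/3}\ge\tfrac12\Lambda U^{2/3}>\kappa(t)
$$
for large $\Lambda$. If $|x-x_*|\le1$, then $|a(x,t)|\le1$. Otherwise, moving from $x$ by a unit distance towards $x_*$ lowers $W$ by at least $|a(x,t)|-1-U$, and $W$ remains positive. In both cases $|a|\le W+U+1$. Therefore
$$
|v|\le3U+W\le\big(3(2/\Lambda)^{3/2}+(2/\Lambda)^{1/2}\big)W^{3/2},
$$
and \eqref{boot} holds for $t\le t_0$ once $\Lambda$ is large in terms of $\eb$ and $K$.

\emph{Step 2: the first failure.} Inequalities \eqref{boot} hold for all large $|x|$, uniformly in $t$. If they fail somewhere, there is thus a first time $t_*>t_0$ at which one of them becomes an equality, at some point $x_0$. Pass to the frame \eqref{frame} and put
$$
H=W(0,t_*),\qquad r=H^{-1/2},\qquad\theta=\min\{1,t_*\}.
$$
Since $H\ge\kappa(t_*)$ and $t_*>t_0$, we have
\begin{equation}\label{thetaH}
H\ge K,\qquad\theta H^2\ge K^2/2 .
\end{equation}
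In particular, $r\le1$, $r^4<t_*$ and $r\le\sqrt{\theta H}$. We show that
\begin{equation}\label{cyl}
W(x,t)\le\tfrac32H-\big(m(t_*)-m(t)\big)\qquad\text{on}\quad\mathcal C=[-r,r]\times[t_*-r^4,t_*].
\end{equation}
For $t=t_*$ and small $\eb$, this follows from $|(W^{-1/2})_x|\le\frac12\sqrt\eb$. Suppose now that $W\le2H$ on $[-r,r]\times[t_1,t_*]$ for some $t_1\ge t_*-r^4$. On this set,
\begin{equation}\label{vcyl}
|v|\le\sqrt{8\eb}\,r^{-3},\qquad|a|\le r,\qquad|f(u)-f(0)|\le|v|+r .
\end{equation}
So the oscillation of $W(\cdot,t)$ on $[-r,r]$ is at most $C\sqrt\eb H$. Testing \eqref{W} with $k_r$ and moving the derivatives in $v_{xxx}$ and $g$ onto $k_r$, we also get
$$
\Big|\frac d{dt}\int k_r(W-m)\,dx\Big|\le C(\sqrt\eb\,r^{-6}+1).
$$
Hence the oscillation of $W-m$ on $[-r,r]\times[t_1,t_*]$ is at most $C(\sqrt\eb H+H^{-2})$, which is less than $H/2$ for small $\eb$ and large $K$. This gives the inequality in \eqref{cyl} for $t\ge t_1$. Since $m$ is nondecreasing, it improves the assumed bound $2H$ to $\frac32H$. By continuity, \eqref{cyl} and \eqref{vcyl} hold on all of $\mathcal C$.

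\emph{Step 3: the first inequality cannot fail.} Suppose that $H=\kappa(t_*)$. As $\kappa$ is decreasing,
$$
m(t_*)-m(t_*-r^4)\ge2r^4H^3=2H .
$$
Then \eqref{cyl} gives $W(0,t_*-r^4)<0$, contrary to the choice of $t_*$.

\emph{Step 4: the second inequality cannot fail.} Suppose that $v(0,t_*)^2=\eb H^3$. By \eqref{W}, the function $V(\xi,s)=r^3v(r\xi,t_*+r^4s)$ solves the equation of Lemma \ref{L.holder} with
$$
B_1=-\tfrac12V^2-r^3aV,\qquad B_2=r^5(f(u)-f(0)).
$$
The bounds required there follow from \eqref{vcyl}, and $|V(0,0)|=\sqrt\eb$. Therefore
$$
\int_{-r}^rv(x,t_*)^2\,dx\ge c(\sqrt\eb)H^{5/2}.
$$
On the other hand, Lemma \ref{L.energy}, \eqref{cyl} and \eqref{thetaH} give
$$
\int_{-r}^rv(x,t_*)^2\,dx\le C\theta^{-1/2}H^{3/2}\le CK^{-1}H^{5/2},
$$
where $C$ does not depend on $K$ or $\Lambda$. For large $K$, this is a contradiction.

Thus \eqref{boot} holds, and $W>0$ gives \eqref{lower}. Now let $T=1$. On $[x_*-1,x_*+1]$ we have $|a|\le1$ and
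$$
W(\cdot,1)\le H:=C\big(U+(h-\psi)_+(x_*,1)\big).
$$
Lemma \ref{L.energy} with this $H$, $\theta=t_*=1$ and $x_0=x_*$ yields \eqref{locen}.
\end{proof}

The following consequence converts the lower bound for $h$ into a bound for the energy.

\begin{corollary}\label{Cor.mean}
Let $|u|\le U$ on $\R\times[s,s+T]$, where $U,T\ge1$. Then, for every $x_0\in\R$,
\begin{equation}\label{mean}
\int_s^{s+T}\!\!\int_{x_0-1}^{x_0+1}u^2\,dx\,dt\le C\Big(T+U^{2/3}+\|h(\cdot,s)-Q_{T+1}h(\cdot,s)\|_{L^\infty}\Big).
\end{equation}
\end{corollary}
\begin{proof}
Let $s=0$. The parabola \eqref{psi} with $T_1=T+1$ and $\psi_*=Q_{T+1}h(\cdot,0)(x_*)$ lies below $h$ at $t=0$. Since $x_*$ is arbitrary, \eqref{lower} gives
$$
h(\cdot,T)\ge Q_{T+1}h(\cdot,0)-C(T+U^{2/3}).
$$
Now multiply \eqref{h} by $\chi=(1+(x-x_0)^2)^{-1}$ and integrate:
$$
\frac12\int_0^T\!\!\int\chi u^2=\int\chi\big(h(\cdot,0)-h(\cdot,T)\big)+\int_0^T\!\!\int\big(\chi'''u-\chi'(f(u)-f(0))\big).
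$$
The last integrand is at most $C\chi|u|\le\frac14\chi u^2+C\chi$, and \eqref{mean} follows.
\end{proof}

\section{Global existence and bounds on the whole line}\label{s4}

Estimates \eqref{upper} and \eqref{lower} say that $h$ follows the Hopf--Lax semigroup up to a controlled error. We now use them on all dyadic time scales at once. On each large scale, the slope can increase only by a bounded amount.

\begin{proposition}\label{Prop.log}
There are absolute constants $A\ge1$ and $C_*$ with the following property. Let $|u|\le U$ on $\R\times[t-\sigma_*,t]$, and suppose that
$$
U\ge A,\qquad\sigma_*\ge(A/U)^{4/3},\qquad\|u(t)\|_{L^\infty}>U/2 .
$$
Then
\begin{equation}\label{logprop}
U\le C_*\big(\Lip Q_{\sigma_*}h(\cdot,t-\sigma_*)+\log(2+\sigma_*)\big).
\end{equation}
\end{proposition}

\begin{proof}
In this proof, $C$ and $c$ are independent of $A$. Put
$$
\tau=(A/U)^{4/3}\le1,\qquad G(\sigma)=Q_\sigma h(\cdot,t-\sigma),\quad\tau\le\sigma\le\sigma_* .
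$$

\emph{Step 1: neighbouring scales.} Let $\tau\le\sigma<\sigma'\le\min\{2\sigma,\sigma_*\}$. Applying $Q_\sigma$ to \eqref{upper}, we get
$$
G(\sigma)\le G(\sigma')+CU(\sigma^{1/4}+\sigma^{1/2}).
$$
For the opposite bound, fix $x$ and consider
$$
\psi(y,s)=G(\sigma')(x)-\frac{(y-x)^2}{2(t-s)},\qquad t-\sigma'\le s\le t-\sigma .
$$
By the definition of $G(\sigma')$, we have $\psi\le h$ at $s=t-\sigma'$. After the scaling \eqref{scal} with $r=\min\{1,\sigma^{1/4}\}$, the gap $T_1-T$ in \eqref{psi} equals $\sigma r^{-4}\ge1$, and $u$ is bounded by $r^3U\ge1$. So Theorem \ref{Th.key} applies. In the original variables, it gives
$$
h(y,t-\sigma)+\frac{(y-x)^2}{2\sigma}\ge G(\sigma')(x)-C(\sigma r^{-6}+U^{2/3}),\qquad y\in\R .
$$
We minimize over $y$ and use $\sigma r^{-6}\le\sigma+\sigma^{-1/2}$ and $\sigma^{-1/2}\le U^{2/3}\le U\sigma^{1/4}$. Together with the upper bound, this shows that
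$$
\|G(\sigma)-G(\sigma')\|_{L^\infty}\le C\big(\sigma+U\sigma^{1/4}+U\sigma^{1/2}\big).
$$
By Lemma \ref{L.lip},
$$
\Lip G(\sigma)\le\Lip G(\sigma')+C\big(1+U^{1/2}\sigma^{-3/8}+U^{1/2}\sigma^{-1/4}\big).
$$

\emph{Step 2: summation.} Add these inequalities along the sequence $\sigma_j=\min\{2^j\tau,\sigma_*\}$. It reaches $\sigma_*$ after at most $C(\log(2+\sigma_*)+\log U)$ steps. Since $\tau\le1$ and $U^{1/2}\tau^{-3/8}=UA^{-1/2}$, we obtain
$$
\Lip G(\tau)\le\Lip G(\sigma_*)+C\big(\log(2+\sigma_*)+\log U+UA^{-1/2}\big).
$$
Suppose that \eqref{logprop} fails with a constant $C_*$ that is large in terms of $A$. Then $U$ is large, the last term dominates, and
\begin{equation}\label{lipG}
\Lip G(\tau)\le CUA^{-1/2}.
\end{equation}

\emph{Step 3: the smallest scale.} Apply \eqref{scal} with $r=\tau^{1/4}$ and translate time, so that $[t-\tau,t]$ becomes $[0,1]$. Keeping the same notation, we now have
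$$
|u|\le A,\qquad|u(x_*,1)|>A/2\ \text{ for some }x_*,\qquad\Lip Q_1h(\cdot,0)\le CA^{1/2},
$$
where the last bound is \eqref{lipG}. Take the parabola \eqref{psi} with $T_1=2$ and $\psi_*=Q_2h(\cdot,0)(x_*)$. It lies below $h$ at time $0$. By \eqref{upper}, and by \eqref{Q} applied to $Q_1h(\cdot,0)$,
$$
(h-\psi)(x_*,1)\le\big(Q_1h(\cdot,0)-Q_1Q_1h(\cdot,0)\big)(x_*)+CA\le CA .
$$
Hence \eqref{locen} gives
$$
\int_{x_*-1}^{x_*+1}u(x,1)^2\,dx\le CA^{3/2}.
$$
On the other hand, Lemma \ref{L.holder} with $\delta=1/2$ applies to
$$
V(\xi,s)=A^{-1}u(x_*+A^{-1/3}\xi,\,1+A^{-4/3}s),
$$
and shows that the same integral is at least $cA^{5/3}$. Since $5/3>3/2$, this is a contradiction if $A$ is a sufficiently large absolute constant.
\end{proof}

\begin{theorem}\label{Th.line}
Let $f$ satisfy \eqref{f} and let $u_0\in L^\infty(\R)$. Then the solution of \eqref{CH} exists for all $t\ge0$ and satisfies
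\begin{equation}\label{line1}
\|u(t)\|_{L^\infty}\le C\big(\|u_0\|_{L^\infty}+\log(2+t)\big).
\end{equation}
Moreover, for every $T\ge1$,
\begin{equation}\label{line2}
\sup_{x_0\in\R}\frac1T\int_0^T\!\!\int_{x_0-1}^{x_0+1}u^2\,dx\,dt\le C\big(1+\|u_0\|^2_{L^\infty}\big).
\end{equation}
\end{theorem}

\begin{proof}
Let $[0,T]$ be an interval on which the solution exists, and let $U$ be the supremum of $|u|$ there. We may assume that $U\ge C_1(1+\|u_0\|_{L^\infty})$, with a large absolute constant $C_1$. Choose $t\le T$ with $\|u(t)\|_{L^\infty}>U/2$. By \eqref{local},
$$
t\ge c(1+\|u_0\|_{L^\infty})^{-4/3}\ge(A/U)^{4/3}.
$$
So Proposition \ref{Prop.log} applies with $\sigma_*=t$. Since $\Lip Q_th(\cdot,0)\le\|u_0\|_{L^\infty}$, it gives $U\le C(\|u_0\|_{L^\infty}+\log(2+T))$. This proves \eqref{line1} and global existence.

Estimate \eqref{line2} follows from Corollary \ref{Cor.mean}. Indeed, by \eqref{Q} the last term in \eqref{mean} is at most $T\|u_0\|_{L^\infty}^2$, and by \eqref{line1} we have $U^{2/3}\le CT(1+\|u_0\|_{L^\infty}^2)$.
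\end{proof}

\section{Dissipative estimate and extensivity in the periodic case}\label{s5}

Let now $u_0$ be $L$-periodic with zero mean. Both properties are preserved by \eqref{CH}, so $h(\cdot,t)$ is $L$-periodic for all $t$.

\begin{theorem}\label{Th.per}
Let $f$ satisfy \eqref{f}, let $L\ge2$, and let $u_0\in L^\infty(\R)$ be $L$-periodic with zero mean. Then
\begin{equation}\label{per1}
\|u(t)\|_{L^\infty}\le C2^{-t/L}\|u_0\|_{L^\infty}+C\log L .
\end{equation}
Moreover, for all $s\ge0$ and $T\ge1$,
\begin{equation}\label{per2}
\sup_{x_0\in\R}\frac1T\int_s^{s+T}\!\!\int_{x_0-1}^{x_0+1}u^2\,dx\,dt\le C+\frac{CL}T\big(2^{-s/L}\|u_0\|_{L^\infty}+\log L\big).
\end{equation}
In particular, \eqref{main} holds.
\end{theorem}

\begin{proof}
For $t\ge L$, we use Proposition \ref{Prop.log} with $\sigma_*=L$. Periodicity gives $\Lip Q_Lh(\cdot,t-L)\le1/2$, and so
$$
\|u(t)\|_{L^\infty}\le\max\Big\{C\log L,\ \tfrac12\sup_{t-L\le s\le t}\|u(s)\|_{L^\infty}\Big\}.
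$$
Let $N_j$ be the supremum of $|u|$ over $jL\le t\le(j+1)L$. Then
$$
N_j\le\max\{C\log L,\ N_{j-1}/2\},\qquad j\ge1,
$$
while $N_0\le C(\|u_0\|_{L^\infty}+\log L)$ by \eqref{line1}. This proves \eqref{per1}.

Next, $Q_{T+1}h(\cdot,s)\ge\min h(\cdot,s)$, so the last term in \eqref{mean} is at most $L\|u(s)\|_{L^\infty}$. Corollary \ref{Cor.mean} and \eqref{per1} now give \eqref{per2}. Averaging over $x_0\in(0,L)$ and letting $T\to\infty$, we get the first estimate in \eqref{main}.
\end{proof}

Equation \eqref{CH} generates a smoothing semigroup in the space of $L$-periodic functions with zero mean, endowed with the norm $\|\cdot\|$ of $L^2(0,L)$. By \eqref{per1}, it has a global attractor $\mathcal A_L$, which is contained in the ball of radius $C\log L$ in $L^\infty$.

\begin{corollary}\label{Cor.dim}
For $L\ge2$, the Hausdorff and fractal dimensions of $\mathcal A_L$ are at most $CL$. For the KS equation, they are also at least $L/\pi-2$.
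\end{corollary}

\begin{proof}
The energy identity and \eqref{f} give
$$
\frac12\frac d{dt}\|u\|^2+\|u_{xx}\|^2\le\|u_x\|^2\le\frac12\|u\|^2+\frac12\|u_{xx}\|^2 .
$$
Together with \eqref{per2}, this implies
\begin{equation}\label{ux}
\limsup_{T\to\infty}\ \sup_{u_0\in\mathcal A_L}\frac1T\int_0^T\|u_x\|^2\,dt\le CL .
\end{equation}

We use two standard facts from \cite[Chapters V, VI and Appendix]{Te}. The first is the Lieb--Thirring inequality: if $\varphi_1,\dots,\varphi_N$ are smooth, periodic, orthonormal and have zero mean, then $\rho=\sum\varphi_j^2$ satisfies
$$
\int_0^L\rho^3\,dx\le C\sum\|\varphi_j'\|^2 .
$$
By scaling, $C$ is independent of $L$. The second is the volume contraction theorem. Let $q_N$ be the upper limit, as $T\to\infty$, of the largest time average over $[0,T]$ of the $N$-dimensional trace of the linearized operator along a trajectory on the attractor. If $q_N\le-\alpha N^5+\beta$ for all $N$, with $\alpha,\beta>0$, then both dimensions are at most $C(1+(\beta/\alpha)^{1/5})$.

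In our case, the trace on the span of the $\varphi_j$ equals
$$
-\sum\|\varphi_j''\|^2+\sum\int_0^Lf'(u)\varphi_j\varphi_j''\,dx-\frac12\int_0^Lu_x\rho\,dx .
$$
We estimate it using $|u_x|\rho\le|u_x|^{3/2}+\rho^3$, the Lieb--Thirring inequality, $\|\varphi_j'\|^2\le\|\varphi_j''\|$ and $\sum\|\varphi_j''\|^2\ge cN^5L^{-4}$. The result is the upper bound
$$
-cN^5L^{-4}+CN+C(L+\|u_x\|^2).
$$
By \eqref{ux} and Young's inequality, $q_N\le-cN^5L^{-4}+CL$. This gives the upper estimate.

For the KS equation, the attractor contains the unstable manifold of $u=0$. Its dimension is twice the number of integers $j$ with $0<2\pi j/L<1$, which is at least $L/\pi-2$.
\end{proof}

\section{The convective Cahn--Hilliard equation with the cubic nonlinearity}\label{s6}

We conclude with the model of \cite{GNDZ},
\begin{equation}\label{cubic}
w_t+Dww_x=(-w_{xx}+w^3-w)_{xx},
\end{equation}
where $D>0$ is the strength of the driving. The cubic does not satisfy \eqref{f}. However, our bounds are only logarithmic, so they apply to \eqref{cubic} on intervals of time and space that are exponentially long in $D$.

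\begin{corollary}
There are absolute constants $c_0,D_0>0$ such that the following holds whenever $D\ge D_0$ and $\|w_0\|_{L^\infty}\le c_0$. The solution of \eqref{cubic} exists for $t\le e^{c_0D}$ and satisfies
$$
\|w(t)\|_{L^\infty}\le C\big(\|w_0\|_{L^\infty}+D^{-1}\log(2+t)\big).
$$
If, in addition, $w_0$ is $L$-periodic with zero mean and $2\le L\le e^{c_0D}$, then the solution is global and
$$
\limsup_{T\to\infty}\frac1{TL}\int_0^T\!\!\int_0^Lw^2\,dx\,dt\le\frac C{D^2},\qquad\limsup_{t\to\infty}\|w(t)\|_{L^\infty}\le\frac{C\log L}D .
$$
\end{corollary}

\begin{proof}
The function $u=Dw$ solves \eqref{CH} with $f(u)=D^{-2}u^3-u$. On $|u|\le D/2$ we have $-1\le f'\le-1/4$, so $f$ can be modified outside this interval to satisfy \eqref{f}. If $c_0$ is small and $D_0$ is large, then \eqref{line1} and \eqref{per1} keep the solution of the modified equation in $|u|\le D/2$ for the times stated. It therefore solves the original equation, and Theorems \ref{Th.line} and \ref{Th.per} give the estimates.
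\end{proof}

\begin{remark}
The logarithms in \eqref{line1} and \eqref{per1} have a single source: the number of dyadic scales in Step 2 of the proof of Proposition \ref{Prop.log}. For Hamilton--Jacobi equations with a general bounded time-dependent potential, such a logarithmic growth of velocities does occur, see \cite{KKS}. Removing the logarithms, if this is possible, should therefore require more information about \eqref{KS} than the comparison estimates \eqref{upper} and \eqref{lower}. The bounds for the mean energy and for the dimension contain no such loss.
\end{remark}

\end{document}
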